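\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\hook}{\lrcorner\,}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\mfg}{\mathfrak g}
\newcommand{\mfk}{\mathfrak k}
\numberwithin{equation}{section}

\begin{document}

\title[Complete $\G_2$-manifolds of cohomogeneity one]{On the classification of complete $\G_2$-manifolds of cohomogeneity one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complete simply connected Riemannian manifolds with holonomy $\G_2$ on which a compact Lie group acts with cohomogeneity one. This extends the results of Cleyton and Swann for simple groups and of Foscolo, Haskins and Nordstr\"om for $\SU(2)\times\SU(2)\times\U(1)$. The main case is the group $\SU(2)\times \SU(2)$. We prove that for this group completeness forces an additional circle symmetry, except on one plane bundle over $S^2\times S^3$.

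On that bundle we determine all complete solutions of the Hitchin flow without additional symmetry. Up to scale they form a single continuous family, with exactly one member for each value $s\in(0,1)$ of a parameter describing the shape of the singular orbit. These metrics are $\G_2$-analogues of the Atiyah--Hitchin metric.
\end{abstract}

\maketitle

\section{Introduction}

If a compact Lie group acts with cohomogeneity one on a manifold with holonomy $\G_2$, the geometry of the principal orbits evolves by the Hitchin flow \cite{Hitchin}, which is then a system of ordinary differential equations. The first complete metrics with holonomy $\G_2$, due to Bryant and Salamon \cite{BS}, are of this kind, and it is a basic problem to find all complete solutions. Cleyton and Swann \cite{CS} solved it for simple groups. The essential remaining case is that of $\SU(2)\times\SU(2)$, where the flow is a Hamiltonian system with three degrees of freedom, see \cite{Br}, \cite{Chong}, \cite{MS}. The complete examples of \cite{BGGG}, \cite{Bog} and \cite{FHN} all have an additional circle symmetry, which removes one degree of freedom. Under the assumption of this symmetry, Foscolo, Haskins and Nordstr\"om \cite{FHN} obtained a classification.

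The assumption is a real restriction. Most local solutions which close smoothly on a singular orbit $S^3$ do not satisfy it, and one has to decide whether any of them is complete. Moreover, Hori, Hosomichi, Page, Rabad\'an and Walcher \cite{Hori} predicted a family of complete metrics without the circle symmetry, called $\mathbb A_7$, which should play the role of the Atiyah--Hitchin metric in $\G_2$-geometry. To our knowledge, the only existence proof for metrics of this type is by gluing, near a degenerate limit, in the work \cite{FHN2} on asymptotically locally conical $\G_2$-manifolds.

In this paper we remove the assumption and complete the classification, see Theorem \ref{thm:main}. Up to scale, a complete simply connected manifold with holonomy $\G_2$ and of cohomogeneity one under a compact group is one of the Bryant--Salamon spaces $\Lambda^2_-S^4$ and $\Lambda^2_-\CC P^2$, or belongs to the list of \cite{FHN}, or is one of the metrics $g_s$, $0<s<1$, of Theorem \ref{thm:A7}. The latter theorem gives existence and uniqueness of the $\mathbb A_7$ metrics on their whole parameter range. Our proofs do not use \cite{FHN2}.

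Our treatment of the singular orbit draws on the work of Belgun, Cort\'es, Freibert and Goertsches \cite{BCFG} on solvable groups, which builds on that of Conti \cite{Conti}. They evaluate the invariant forms on Killing fields along a normal geodesic. For central Killing fields the flow equations make these values constant, and a singular orbit forces the constants to vanish. The Cheeger--Gromoll theorem deals with the case in which there is no singular orbit. The Lie algebra $\su(2)\oplus\su(2)$ has no centre, but we find combinations of the same values which are \emph{monotone} along the flow. In Section \ref{sec:nonex} we show that completeness forces one of them to be negative, unless there is an additional symmetry. In Section \ref{sec:sing} we show that the singular orbit forces it to start at zero, or produces the symmetry directly, with a single exception. The exception is treated in Section \ref{sec:A7} by a shooting argument and a comparison principle. The form of the equations, the local solutions near the singular orbit and the idea of comparing two coefficient functions together with their derivatives are taken from \cite{FHN}.

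\section{Flow equations on $\SU(2)\times\SU(2)$}\label{sec:flow}

In this section we recall the Hitchin flow on $G_0:=\SU(2)\times\SU(2)$, following \cite{Br}, \cite{MS} and \cite{FHN}. Throughout, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$. We use bases $E_i$ and $E_i'$ of the two factors $\su(2)$ with $[E_i,E_j]=E_k$ and $[E_i',E_j']=E_k'$. The dual left-invariant forms satisfy $de_i=-e_{jk}$ and $de_i'=-e'_{jk}$, where $e_{jk}=e_j\wedge e_k$.

Let $\varphi=dt\wedge\omega_t+\rho_t$ be a left-invariant parallel $\G_2$-structure on $G_0\times I$ with metric $dt^2+g_t$. Then $(\omega_t,\rho_t)$ is a solution of the Hitchin flow. In particular, $\omega\wedge\rho=0$, $d\rho=0$, $d(\omega^2)=0$ and $\dot\rho=d\omega$.

\begin{lemma}\label{lem:normal}
After a suitable choice of the bases, and possibly replacing $\varphi$ by $-\varphi$, there are constants $p,q$ and functions $a_i(t)$ with $\dot a_i>0$ such that
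\begin{equation}\label{eq:phi}
\varphi=p\,e_{123}+q\,e'_{123}+d\Big(\sum_i a_i\,e_i\wedge e_i'\Big).
\end{equation}
\end{lemma}

\begin{proof}
Write $\omega=\sigma+\alpha+\alpha'$, where $\sigma=\sum B_{lm}e_l\wedge e_m'$ and $\alpha,\alpha'$ are two-forms on the factors. The condition $d(\omega^2)=0$ gives $\alpha\wedge\sigma=\alpha'\wedge\sigma=0$. Hence $\omega^3=\sigma^3$, so $B$ is invertible and $\alpha=\alpha'=0$. Being closed, $\rho$ equals $p\,e_{123}+q\,e_{123}'+d\sum A_{lm}e_l\wedge e_m'$, and $\dot\rho=d\omega$ says that $p,q$ are constant and $\dot A=B$. The condition $\omega\wedge\rho=0$ says that $B^TA$ and $BA^T$ are symmetric.

Fix $t_0$. Changing the sign of $\varphi$ if necessary and acting by $\SO(3)\times\SO(3)$, we make $B(t_0)$ diagonal with positive entries. Then $A(t_0)$ is symmetric and commutes with $B(t_0)$, so we may take it diagonal too. The structure at $t_0$ is now invariant under the three automorphisms which change the signs of $E_j,E_k,E_j',E_k'$. The flow preserves this invariance, so $A(t)$ is diagonal for all $t$.
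\end{proof}

The indices can be permuted arbitrarily by a further change of the bases. Set $x_i:=\dot a_j\dot a_k$ and
\[
F:=-\sum_i a_i^4+2\sum_i a_j^2a_k^2-4(p-q)a_1a_2a_3-2pq\sum_i a_i^2-p^2q^2,
\qquad F_i:=\frac{\partial F}{\partial a_i}.
\]
The metric is determined by $6g(X,Y)\,\mathrm{vol}=(X\hook\varphi)\wedge(Y\hook\varphi)\wedge\varphi$. Using
\[
(E_1\hook\rho)\wedge\rho=-2(a_2a_3-pa_1)\,e_{123}\wedge e'_{23}+(a_2^2+a_3^2-a_1^2+pq)\,e_{23}\wedge e'_{123}
\]
and its analogues, one finds
\begin{equation}\label{eq:metric}
g_t=\sum_i\frac{(a_ja_k-pa_i)\,e_i^2+(a_ja_k+qa_i)\,e_i'^2+(a_i^2-a_j^2-a_k^2-pq)\,e_ie_i'}{x_i}
\end{equation}
and $\sqrt F=2\dot a_1\dot a_2\dot a_3$. So the $i$-th block of $g_t$ has determinant $\dot a_i^2$, and the volume density of $g_t$ is $\frac12\sqrt F$. In Hitchin's Hamiltonian form \cite{Hitchin}, \cite{FHN}, the flow equations are
\begin{equation}\label{eq:flow}
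\dot a_i=\frac{\sqrt{x_1x_2x_3}}{x_i},\qquad \dot x_i=\frac{F_i}{2\sqrt F},\qquad \sqrt F-2\sqrt{x_1x_2x_3}=0.
\end{equation}
The left-hand side of the last equation is a first integral of the other two. By a \emph{solution} we mean a solution of \eqref{eq:flow} with $x_i>0$ for which \eqref{eq:metric} is positive definite. Every solution defines a parallel $\G_2$-structure by \eqref{eq:phi}.

We shall use the functions
\begin{equation}\label{eq:PQ}
\begin{split}
P_i&:=(a_j+a_k)^2-(a_i+p)(a_i-q)=x_i\,|E_i-E_i'|^2>0,\\
Q_i&:=(a_i-p)(a_i+q)-(a_j-a_k)^2=x_i\,|E_i+E_i'|^2>0.
\end{split}
\end{equation}
Expanding the product gives $F=P_iQ_i-(p+q)^2a_i^2$. Together with \eqref{eq:flow} this yields
\begin{equation}\label{eq:pair}
\frac{d}{dt}(x_k-x_j)=\frac{2P_i}{\sqrt F}(a_j-a_k),\qquad
\frac{d}{dt}(x_j+x_k)=\frac{2Q_i}{\sqrt F}(a_j+a_k),
\end{equation}
where $x_k-x_j=\dot a_i(\dot a_j-\dot a_k)$. Finally, $\dot a_ix_i=\frac12\sqrt F$ implies
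\begin{equation}\label{eq:log}
d\log x_i=\frac{F_i}{F}\,da_i .
\end{equation}

\section{Compact group actions}\label{sec:groups}

In this section $M$ is a complete simply connected Riemannian manifold with holonomy $\G_2$ and parallel three-form $\varphi$. A compact connected Lie group $G$ acts on $M$ effectively, isometrically and with cohomogeneity one. Since the parallel three-form is unique up to a factor, $G$ preserves it.

As $M$ is Ricci-flat and irreducible, it is non-compact by Bochner's theorem and contains no line by the Cheeger--Gromoll theorem \cite{CG}, cf.\ \cite[Proposition 5.1]{BCFG}. Hence $M/G=[0,\infty)$, and $M$ is the normal bundle of the only non-principal orbit $N=G/K$. This orbit is simply connected, so $K$ is connected and $N$ has codimension at least two. We denote by $H\subseteq K$ the principal isotropy group.

\begin{prop}\label{prop:groups}
The semisimple part $G'$ of $G$ is transitive on the principal orbits. Moreover, one of the following holds.
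\begin{enumerate}
\item[(a)] $G'$ is simple and its principal isotropy group has maximal rank.
\item[(b)] $\mfg'=\su(2)^2$, or $\mfg'=\su(2)^3$ with diagonal principal isotropy algebra. In both cases $G_0$ acts on $M$ with cohomogeneity one and finite principal isotropy group.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $G'$ is not transitive on $G/H$. Then $G/H$ fibres over a torus and has infinite fundamental group. As it is a sphere bundle over $N$, the codimension of $N$ is two. Since $N$ is simply connected, $G'$ is transitive on $N$ with connected isotropy group $L$. The group $L$ is not transitive on the normal circle, so it acts trivially on the normal plane. Thus $L$ lies in the subgroup $\SU(2)\subset\G_2$ fixing this plane. As $\dim G'=5+\dim L$, the pair $(\mfg',\mathfrak l)$ is $(\su(3),\su(2))$ or $(\su(2)^2,\mathfrak u(1))$.

Let $n_1,n_2$ be an orthonormal basis of the normal plane, let $\eta$ be the one-form on $N$ dual to $n_1\times n_2$, and put $D=\ker\eta$. Then $\varphi|_N=\eta\wedge\omega_1$, where $\omega_1$, $n_1\hook\varphi$ and $n_2\hook\varphi$ restrict to a basis of $\Lambda^2_+D^*$. The group $K$ rotates the last two forms non-trivially, so the self-dual part of $d\eta|_D$ is a multiple of $\omega_1$. On the other hand, $d\varphi=0$ gives $d\eta\wedge\omega_1=0$ on $D$. Hence $d\eta|_D$ is anti-self-dual.

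In the first case, $\eta$ is the invariant contact form on $S^5$, and $d\eta|_D$ is $\SU(2)$-invariant and hence self-dual. This is a contradiction. In the second case, $L$ acts on $D$ with equal weights, so we may assume that $\mathfrak l=\RR(E_3+E_3')$ and that $\eta$ is a multiple of $e_3-e_3'$. The $L$-invariant two-forms on $D$ have the basis
\[
e_{12}-e'_{12},\quad e_1\wedge e_1'+e_2\wedge e_2',\quad e_1\wedge e_2'-e_2\wedge e_1',\quad e_{12}+e_{12}',
\]
which is orthogonal for the wedge product. The squares of the first three have the same sign and that of the fourth has the opposite sign. As $\Lambda^2_+D^*$ consists of invariant forms, the first three have positive square. So $d\eta\wedge d\eta>0$ on $D$, again a contradiction.

Thus $G'$ is transitive on $G/H$. Its isotropy algebra is a subalgebra of $\su(3)$, of dimension $0,1,2,3,4$ or $8$, and contains no ideal of $\mfg'$. Counting dimensions leaves $\su(2)^2$, $\su(3)$, $\su(2)^3$, $\mathfrak{sp}(2)$ and $\mfg_2$, with isotropy algebras of dimension $0,2,3,4$ and $8$. In the simple cases these have rank two. For $\su(2)^3$, an isotropy algebra which is diagonal in only two factors would have a three-dimensional fixed space, which is impossible in $\su(3)$. So it is diagonal in all three, and any two factors are transitive.
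\end{proof}

\section{Non-existence of complete solutions}\label{sec:nonex}

In this section we derive the obstruction to completeness. It involves the quantities
\[
U_i:=\dot a_i\,(a_j-a_k)(\dot a_j-\dot a_k),\qquad W:=a_2x_2-a_1x_1=\dot a_3\,(a_2\dot a_1-a_1\dot a_2).
\]
They play a role similar to that of the conserved quantities of \cite[Section 4]{BCFG}.

\begin{lemma}\label{lem:U}
For every solution, either $a_j\equiv a_k$, or $U_i$ is strictly increasing and $a_j-a_k$ has at most one zero. Moreover,
\begin{equation}\label{eq:W}
\dot W=\frac{2(a_1^2-a_2^2)(a_1^2+a_2^2-a_3^2+pq)}{\sqrt F}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:pair}, the functions $u=a_j-a_k$ and $v=x_k-x_j$ satisfy the linear system $\dot u=v/\dot a_i$, $\dot v=2P_iu/\sqrt F$. So either they vanish identically or they have no common zero. In the latter case $U_i=uv$ has derivative $v^2/\dot a_i+2P_iu^2/\sqrt F>0$. Equation \eqref{eq:W} follows from
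\begin{equation}\label{eq:ax}
\frac{d}{dt}(a_ix_i)=\frac{F+a_iF_i}{2\sqrt F}
\end{equation}
and $a_2F_2-a_1F_1=4(a_1^2-a_2^2)(a_1^2+a_2^2-a_3^2+pq)$.
\end{proof}

In particular, the order of $a_1,a_2,a_3$ does not change for large $t$.

\begin{thm}\label{thm:obstruction}
Consider a solution on an interval $(t_0,\infty)$, numbered so that $a_1\geq a_2\geq a_3$ for large $t$. Then either $a_1\equiv a_2$, or $U_3<0$ on all of $(t_0,\infty)$.
\end{thm}

\begin{proof}
Assume the contrary. By Lemma \ref{lem:U}, the functions $u=a_1-a_2$ and $v=x_2-x_1$ are positive and increasing for large $t$. All estimates below are for large $t$, and $c$, $C$ denote positive constants.

From $\dot a_1\dot a_3=x_2>v\geq c$ we get $a_1+a_3\to\infty$, hence $a_1\to\infty$. The inequality $Q_3>0$ gives $u\leq|a_3|+C$. Since $a_3$ is increasing, $|a_3|\leq a_3+C\leq a_2+C$. Therefore
\begin{equation}\label{eq:triangle}
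|a_3|\leq a_2\leq a_1\leq 3a_2,
\end{equation}
and $F+|a_2F_2|\leq Ca_1^4$. Now \eqref{eq:W} yields
\[
\dot W\geq \frac{u\,a_1^3}{\sqrt F}\geq c\,u\,a_1,
\]
so $W\to\infty$. Once $W$ is positive, $a_1/a_2$ is increasing, and so $u\geq c\,a_1$. This improves the last estimate to $\dot W\geq c\,a_1^4/\sqrt F$. By \eqref{eq:ax}, the derivative of $a_2x_2$ is then at most $C\dot W$. As $W\to\infty$, there is $\varepsilon\in(0,1)$ with $W\geq\varepsilon\,a_2x_2$, that is,
\[
\frac{\dot a_2}{a_2}\leq(1-\varepsilon)\frac{\dot a_1}{a_1}.
\]
Thus $a_2\leq Ca_1^{1-\varepsilon}$, which contradicts \eqref{eq:triangle}.
\end{proof}

\section{Singular orbits}\label{sec:sing}

In this section $M$ is as in Section \ref{sec:groups}, and $G_0$ acts on it with cohomogeneity one and finite principal isotropy group $H$. Let $\gamma$ be a unit speed normal geodesic starting on $N=G_0/K$. We pull $\varphi$ back by the smooth map $G_0\times[0,\infty)\to M$, $(g,t)\mapsto g\cdot\gamma(t)$, and apply Lemma \ref{lem:normal}. This gives a solution on $(0,\infty)$ for which $a_i$ and $g_t$ extend smoothly to $t=0$. The kernel of $g_t$ at $t=0$ is $\mfk$. As in \cite{BCFG}, the basic observation is that
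\begin{equation}\label{eq:vanish}
X\hook\omega_0=0,\qquad X\hook\rho_0=0\qquad\text{for all }X\in\mfk,
\end{equation}
because the Killing field of $X$ vanishes at $\gamma(0)$.

\begin{prop}\label{prop:sing}
One of the following holds.
\begin{enumerate}
\item[(a)] Two of the functions $a_i$ coincide, and the action extends to an action of $G_0\times\U(1)$ preserving $\varphi$.
\item[(b)] After renumbering and rescaling, $\mfk=\RR(E_3-E_3')$ and
\begin{equation}\label{eq:initial}
\begin{gathered}
p=-1,\quad q=1,\quad (a_1,a_2,a_3)(0)=(s,-s,1),\\
(\dot a_1,\dot a_2,\dot a_3)(0)=(\beta,\beta,0),\quad \ddot a_3(0)>0
\end{gathered}
\end{equation}
for some $s\in(0,1)$ and $\beta>0$. Moreover, $a_3>a_1$ and $\dot a_3<\dot a_1$ for all $t$.
\end{enumerate}
\end{prop}

\begin{proof}
The connected group $K$ is a finite cover of the sphere $K/H$. So either $K\cong\SU(2)$ and $H$ is trivial, or $K$ is a circle.

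Suppose for the moment that $a_1\equiv a_2$ and that $H$ lies in the torus generated by $E_3$ and $E_3'$. Then the right translations by $\exp\theta(E_3+E_3')$ descend to $M\setminus N$ and preserve $\varphi$. They extend to $M$ by \cite[Proposition 3.4]{BCFG}, since $N$ has codimension at least two. So (a) holds in this situation.

\emph{The case $K\cong\SU(2)$.} By \eqref{eq:vanish}, the form $\omega_0=\sum\dot a_i(0)\,e_i\wedge e_i'$ has a kernel of dimension at least three. Hence at most one $\dot a_i(0)$ is non-zero, and $U_1,U_2,U_3$ all vanish at $t=0$. By Lemma \ref{lem:U} they are non-negative. Theorem \ref{thm:obstruction} now shows that two of the $a_i$ coincide, and we are in case (a).

\emph{The case of a circle.} The kernel of \eqref{eq:metric} at $t=0$ lies in one block, say $\mfk=\RR X$ with $X=\lambda E_3+\mu E_3'$. The determinants of the blocks show that $\dot a_1(0),\dot a_2(0)>0$ and $\dot a_3(0)=0$. Since $N$ has codimension two, $|X|$ and the volume density vanish exactly to first order at $t=0$. Thus $\ddot a_3(0)>0$. Also $U_3(0)=0$, so $U_3>0$ for $t>0$ unless $a_1\equiv a_2$. Put $b=a_3(0)$. The equation $X\hook\rho_0=0$ reads
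\begin{equation}\label{eq:basic}
\lambda p=\mu b,\qquad \lambda b=-\mu q,\qquad \lambda a_1(0)=\mu a_2(0),\qquad \lambda a_2(0)=\mu a_1(0).
\end{equation}
In particular, $pq=-b^2$.

Suppose first that $a_1(0)=a_2(0)=0$. If $b=0$, then $p=0$ or $q=0$, and $|E_1|^2$ or $|E_1'|^2$ equals $a_2a_3/x_1=O(t^2)$. This is impossible, so $b\neq0$. We claim that $a_1\equiv a_2$, which gives (a). Otherwise we may assume that $u=a_1-a_2>0$ for $t>0$. Put $z=a_1+a_2$. As $u(0)=z(0)=0$, we have
\[
W=\tfrac12\dot a_3\,(z\dot u-u\dot z)=O(t^3).
\]
Both $z$ and $\sqrt F$ vanish exactly to first order, so \eqref{eq:W} gives $\dot W\leq-c\,u$ near $t=0$ for some $c>0$. Hence $W<0$ and $u/z$ is decreasing there, so that $u/t$ is bounded below by a positive constant. But then $W\leq-c't^2$ with $c'>0$, a contradiction.

Suppose now that $a_1(0)$ and $a_2(0)$ are not both zero. Then $\lambda=\pm\mu$ by \eqref{eq:basic}. If $\lambda=\mu$, then $p=b=-q$ and
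\[
x_3\,|E_3+E_3'|^2=Q_3\leq(a_3-b)^2=O(t^4),
\]
although $|X|$ vanishes only to first order. So $\lambda=-\mu$, $p=-b$, $q=b$ and $a_1(0)=-a_2(0)=:s$, where we may assume that $s>0$. From $Q_3(0)>0$ we get $s<|b|$. In
\[
Q_1=(a_1+a_2-a_3+b)(a_1-a_2+a_3+b)
\]
the first factor is positive for small $t>0$ and the second tends to $2(s+b)$. Hence $b>0$, and we rescale so that $b=1$. As $P_3=O(t^2)$, Equation \eqref{eq:pair} gives $\dot a_3(\dot a_1-\dot a_2)=O(t^2)$. This proves \eqref{eq:initial}.

Finally, $U_3>0$ and $a_1>a_2$ for all $t>0$. By Theorem \ref{thm:obstruction}, the two largest functions for large $t$ cannot be $a_1$ and $a_2$. So they are $a_1$ and $a_3$, and the same theorem gives $U_2<0$ for all $t>0$. Since $a_3(0)>a_1(0)$, this is the last assertion of (b).
\end{proof}

\section{Complete solutions of the Hitchin flow without circle symmetry}\label{sec:A7}

In this section we determine the complete solutions satisfying \eqref{eq:initial}. Let $K$ be the circle $\{\exp\theta(E_3-E_3')\}$, acting on $\CC$ by $e^{2i\theta}$, and put
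\[
M_{1,1}:=G_0\times_K\CC .
\]
This is a plane bundle over $N=G_0/K\cong S^2\times S^3$. Its principal isotropy group $H\cong\ZZ_4$ is generated by $\exp\pi(E_3-E_3')$.

From now on $p=-1$ and $q=1$. We write
\[
z=a_1+a_2,\qquad u=a_1-a_2,\qquad w=a_3-a_1,
\]
\[
y_0=a_1+a_2+a_3-1,\qquad y_i=a_j+a_k-a_i+1,\qquad m_l=1/y_l\quad(l=0,\dots,3).
\]
Then $P_i=y_0y_i$, $Q_i=y_jy_k$, $F=y_0y_1y_2y_3$ and
\begin{equation}\label{eq:metric2}
g_t=\sum_i\frac{P_i\,(e_i-e_i')^2+Q_i\,(e_i+e_i')^2}{4x_i},\qquad \frac{F_i}{F}=m_0-m_i+m_j+m_k.
\end{equation}
Note that $P_3=z^2-(a_3-1)^2$ and $Q_3=(a_3+1)^2-u^2$.

The following local result is essentially contained in \cite[Section 4]{FHN}. We include a proof, as we need the leading coefficients.

\begin{lemma}\label{lem:local}
For $s\in(0,1)$ and $\beta>0$ there is a unique solution near $t=0$ which is smooth up to $t=0$ and satisfies \eqref{eq:initial}. It depends continuously on $(s,\beta)$, and it defines a smooth parallel $\G_2$-structure on a neighbourhood of $N$ in $M_{1,1}$. With $\kappa=2\sqrt{1-s^2}$, we have as $t\to0$
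\begin{equation}\label{eq:leading}
z\sim2\beta t,\qquad a_3-1\sim\frac{\kappa t^2}{2\beta},\qquad \frac{du}{da_3}\to\frac{4s\beta^3}{\kappa^3}.
\end{equation}
\end{lemma}

\begin{proof}
Substitute $z=t\zeta$, $a_3=1+t^2c$, $x_1+x_2=t\chi$ and $x_2-x_1=t^2\nu$. For a smooth solution satisfying \eqref{eq:initial}, the new unknowns are smooth up to $t=0$. Put $\Gamma=\sqrt{\zeta^2-t^2c^2}$, $\Delta=\sqrt{\chi^2-t^2\nu^2}$ and $R=\sqrt{(2+t^2c)^2-u^2}$. The differential equations in \eqref{eq:flow} become
\begin{align*}
t\dot u&=2t^2\sqrt{x_3}\,\nu/\Delta,& t\dot x_3&=t^2\big((2+t^2c)\Gamma/R-cR/\Gamma\big),\\
t\dot\zeta&=2\sqrt{x_3}\,\chi/\Delta-\zeta,& t\dot\chi&=2\zeta R/\Gamma-\chi,\\
t\dot c&=\Delta/(2\sqrt{x_3})-2c,& t\dot\nu&=2u\Gamma/R-2\nu.
\end{align*}
This has the form $t\dot Y=\Theta(t^2,Y)$ with $\Theta$ analytic. Given $u(0)=2s$ and $x_3(0)=\beta^2$, the equation $\Theta(0,Y_0)=0$ determines
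\[
\zeta(0)=2\beta,\qquad\chi(0)=2\kappa,\qquad c(0)=\frac{\kappa}{2\beta},\qquad\nu(0)=\frac{4s\beta}{\kappa}.
\]
The linearisation at $Y_0$ is triangular with eigenvalues $0,0,-1,-1,-2,-2$. If no eigenvalue is a positive integer, such a singular initial value problem has a unique smooth solution, which depends continuously on $Y_0$, see \cite{Mal} and \cite[Theorem 4.7]{FH}. By uniqueness $Y$ is even in $t$. The first integral in \eqref{eq:flow} tends to zero as $t\to0$, so it vanishes. The values $Y_0$ give \eqref{eq:leading}.

It remains to check smoothness on $M_{1,1}$. We have
\begin{multline*}
\varphi=\rho_0+d\Big(\tfrac{\zeta}{2}\,t\,(e_1\wedge e_1'+e_2\wedge e_2')+\big(\tfrac u2-s\big)(e_1\wedge e_1'-e_2\wedge e_2')\\
+\tfrac c2\,t^2(e_3-e_3')\wedge(e_3+e_3')\Big).
\end{multline*}
The forms $\rho_0$, $e_1\wedge e_1'-e_2\wedge e_2'$ and $e_3+e_3'$ are $K$-basic, the first by \eqref{eq:basic}. Let $\xi$ be the coordinate on $\CC$. The form $(e_1+ie_2)\wedge(e_1'-ie_2')$ is $K$-horizontal of weight $\pm2$, so its product with $\xi$ or $\bar\xi$ descends to $M_{1,1}$. The real part of this product is $t\,(e_1\wedge e_1'+e_2\wedge e_2')$. Similarly, $t^2(e_3-e_3')=\pm\operatorname{Im}(\bar\xi\,D\xi)$, where $D$ is the covariant derivative for the connection form $\frac12(e_3-e_3')$. As $\zeta$, $u$ and $c$ are even, $\varphi$ is smooth.

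In \eqref{eq:metric2} the coefficient of $(e_3-e_3')^2$ is asymptotic to $t^2$, and the other five have positive limits. So near $N$ the metric is uniformly equivalent to a smooth one. Hence $\varphi$ is a $\G_2$-structure also along $N$, and it is parallel by continuity.
\end{proof}

Let $(0,T)$ be the maximal interval of existence of this solution. All $y_l$ are positive on it and $a_3>1$. Lemma \ref{lem:U} gives
\begin{equation}\label{eq:upos}
u>0,\qquad \dot a_1>\dot a_2,\qquad x_2>x_1\qquad\text{on }(0,T).
\end{equation}
Let $(0,\tau)\subseteq(0,T)$ be the maximal interval on which $w>0>\dot w$. If $\tau<T$, then by Lemma \ref{lem:U} exactly one of $w$ and $\dot w$ vanishes at $\tau$.

\begin{defn}
The pair $(s,\beta)$ is of \emph{type I} if $\tau<T$ and $w(\tau)=0$, of \emph{type II} if $\tau<T$ and $\dot w(\tau)=0$, and of \emph{type III} if $\tau=T$.
\end{defn}

By \eqref{eq:pair}, the zero at $\tau$ is simple. So the pairs of type I and the pairs of type II form open sets.

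\begin{lemma}\label{lem:complete}
If $(s,\beta)$ is of type III, then $T=\infty$. Moreover, $F$ is bounded away from zero for large $t$, and $a_1\to\infty$, $x_1\to\infty$ and $w\to0$.
\end{lemma}

\begin{proof}
Since $\dot a_1$ exceeds $\dot a_2$ and $\dot a_3$, the functions $y_0,y_2,y_3$ are increasing, and $y_1=y_3+2w>y_3$. So all $y_l$ are bounded below by a positive constant on $[T',T)$, for any $T'>0$. By \eqref{eq:metric2},
\[
\dot x_1\geq\tfrac12\sqrt F\,(m_0+m_2)\geq\sqrt{y_1y_3}\,,
\]
and $x_2,x_3>x_1$. The metric is Ricci-flat, so the Riccati equation for the orbits shows that $\log\sqrt F$ is concave. If $T$ were finite, $F$ would thus be bounded on $[T',T)$. Then $\dot a_i=\sqrt F/(2x_i)$, $a_i$ and $\dot x_i$ would be bounded too, and the solution would extend beyond $T$. So $T=\infty$ and $x_1\to\infty$. From $\dot a_1^3\geq\frac12\sqrt F$ we get $a_1\to\infty$.

Finally, $y_0>y_3$ and $y_2>y_1$, so $P_2>Q_2$. By \eqref{eq:pair},
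\[
\frac{d}{dt}(\dot a_2\dot w)=2w\sqrt{P_2/Q_2}\geq2w .
\]
As $\dot a_2\dot w$ stays negative, the decreasing function $w$ is integrable and tends to zero.
\end{proof}

\begin{lemma}\label{lem:shoot}
Fix $s\in(0,1)$. Then $(s,\beta)$ is of type I for $\beta\geq4$ and of type II for small $\beta$.
\end{lemma}

\begin{proof}
On $(0,\tau)$ we have $\dot a_3<\dot a_1<\dot z$ and $0<\dot u<\dot z$. By \eqref{eq:log},
\begin{equation}\label{eq:x3}
d\log x_3=\Big(\frac{2(a_3+1)}{Q_3}-\frac{2(a_3-1)}{P_3}\Big)da_3 .
\end{equation}

Let $\beta\geq4$, and consider the maximal initial part of $(0,\tau)$ on which $x_3>\beta^2/2$ and $a_3<2$. There $z<4$ and $\sqrt F\leq3z$, so
\[
\frac{da_3}{dz}\leq\frac{\dot a_3}{\dot a_1}=\frac{x_1}{x_3}\leq\frac{\sqrt{x_1x_2}}{x_3}=\frac{\sqrt F}{2x_3^{3/2}}\leq\frac{5z}{64}<\frac13 .
\]
Hence $a_3-1\leq5z^2/128\leq\min(z/6,5/8)$. Then \eqref{eq:x3} gives $d\log x_3\geq-dz/32$, so $x_3\geq e^{-1/8}\beta^2$. Both defining inequalities hold with a margin, so they hold on all of $(0,\tau)$. Type III is excluded because $a_1<2$, and type II because $\dot a_3<\dot a_1/3$.

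For the second claim put $k=4-(1+s)^2$ and $z_0=\min(1-s,k/4)$. Consider the part of $(0,\tau)$ on which $z\leq z_0$. There $u\leq1+s$, $a_3\leq2$, $Q_3\geq k$ and $P_3\leq z^2$. So \eqref{eq:pair} gives
\[
\dot x_1=z\sqrt{Q_3/P_3}-u\sqrt{P_3/Q_3}\geq\tfrac12\sqrt k,\qquad
\dot x_2-\dot x_1=2u\sqrt{P_3/Q_3}\leq\sqrt k .
\]
Thus $x_1\geq\frac12\sqrt k\,t$ and $x_2\leq3x_1$. By \eqref{eq:x3}, $x_3\leq e^{6/k}\beta^2$. Since $x_1<x_3$, we obtain $t\leq C\beta^2$ and $\dot a_1^2=x_2x_3/x_1\leq C\beta^2$, and therefore $z\leq C\beta^3$, with constants $C$ depending only on $s$. For small $\beta$ it follows that $z\leq z_0/2$ on all of $(0,\tau)$. Hence $\tau$ is finite and $w\geq1-s-z\geq(1-s)/2$ on $(0,\tau)$. So the type is II.
\end{proof}

To prove uniqueness we compare solutions of type III, using $b=a_3\in(1,\infty)$ as the independent variable. In the next two proofs a prime denotes $d/db$. Put
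\[
A=m_0+m_3=\frac{2z}{P_3},\qquad B=m_1-m_2=\frac{2u}{Q_3},\qquad E=m_0-m_3+m_1+m_2 .
\]
Then $F_1/F=A-B$, $F_2/F=A+B$ and $F_3/F=E$. As $a_1'=x_3/x_1$ and $a_2'=x_3/x_2$, Equation \eqref{eq:log} gives
\begin{equation}\label{eq:second}
\begin{split}
z''&=Ez'-\tfrac12A\,(z'^2+u'^2)+Bz'u'=:\mathcal Z(b,z,u,z',u'),\\
u''&=Eu'-Az'u'+\tfrac12B\,(z'^2+u'^2)=:\mathcal U(b,z,u,z',u'),
\end{split}
\end{equation}
and
\begin{equation}\label{eq:Psi}
\Psi:=\Big(\log\frac{a_1'}{a_2'}\Big)'=Bz'-Au'=\frac{\partial\mathcal Z}{\partial u'}=\frac{\partial\mathcal U}{\partial z'} .
\end{equation}

\begin{lemma}\label{lem:Psi}
Along a solution of type III we have $\Psi>0$.
\end{lemma}

\begin{proof}
The ratio $a_1'/a_2'$ is larger than $1$ and tends to $1$ as $b\to1$. So $\Psi$ is positive at points arbitrarily close to $b=1$, and it suffices to show that $\Psi'>0$ at every zero of $\Psi$.

At such a zero, $(z',u')=\lambda(A,B)$ for some $\lambda>0$. Moreover $(u'/z')'=0$, because $u'/z'$ is a function of $a_1'/a_2'$. Since $\Psi=Az'(B/A-u'/z')$, the sign of $\Psi'$ is that of
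\begin{align*}
\Big(\log\frac BA\Big)'&=\frac{u'}{u}+\frac{2uu'-2(b+1)}{Q_3}-\frac{z'}{z}+\frac{2zz'-2(b-1)}{P_3}\\
&=\lambda\sum_{l=0}^3m_l^2-(m_1+m_2+m_3-m_0).
\end{align*}
For type III we have $a_1'>1$, that is, $\lambda(A+B)>2$. Multiplying the last expression by $A+B=m_0+m_1-m_2+m_3>0$, we therefore obtain a number larger than
\[
2\sum_{l=0}^3m_l^2-(m_1+m_3)^2+(m_0-m_2)^2\geq0.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:unique}
For each $s\in(0,1)$ there is at most one $\beta$ such that $(s,\beta)$ is of type III.
\end{prop}

\begin{proof}
Suppose that $\beta<\tilde\beta$ both have this property, and mark the second solution by a tilde. By \eqref{eq:leading}, which may be differentiated, the inequalities
\begin{equation}\label{eq:order}
\tilde z>z,\qquad\tilde u>u,\qquad\tilde z'>z',\qquad\tilde u'>u'
\end{equation}
hold for $b$ close to $1$. We claim that they hold for all $b$.

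On the domain $z>b-1>0$, $0<u<b+1$, the function $A$ is decreasing in $z$, the function $B$ is increasing in $u$, and
\[
\partial_zE=m_3^2-m_0^2>0,\qquad\partial_uE=m_1^2-m_2^2>0 .
\]
So for $z',u'>0$ both $\mathcal Z$ and $\mathcal U$ are strictly increasing in $z$ and in $u$. At the first point where \eqref{eq:order} fails, we have $\tilde z>z$ and $\tilde u>u$, and one of the last two inequalities becomes an equality.

Suppose that $\tilde z'=z'$ there. For $v\leq\tilde u'$ we have $\tilde B\tilde z'-\tilde Av\geq\tilde\Psi>0$, so \eqref{eq:Psi} gives
\[
\tilde z''=\mathcal Z(b,\tilde z,\tilde u,z',\tilde u')\geq\mathcal Z(b,\tilde z,\tilde u,z',u')>\mathcal Z(b,z,u,z',u')=z''.
\]
Suppose instead that $\tilde u'=u'$. For $v\geq z'$ we have $Bv-Au'\geq\Psi>0$, so
\[
\tilde u''=\mathcal U(b,\tilde z,\tilde u,\tilde z',u')>\mathcal U(b,z,u,\tilde z',u')\geq\mathcal U(b,z,u,z',u')=u''.
\]
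Neither is possible at a first zero of $\tilde z'-z'$ or $\tilde u'-u'$. This proves the claim.

Consequently $\tilde a_1-a_1$ is a positive increasing function of $b$. But by Lemma \ref{lem:complete} both $b-a_1$ and $b-\tilde a_1$ tend to zero, a contradiction.
\end{proof}

Next we describe the geometry at infinity.

\begin{prop}\label{prop:ALC}
For a solution of type III there is $\ell>0$ such that, as $t\to\infty$,
\begin{equation}\label{eq:ALC}
g_t=(1+o(1))\Big(\frac{t^2}{6}\big(e_1^2+e_1'^2+e_3^2+e_3'^2\big)+\frac{t^2}{9}(e_2-e_2')^2+\frac{\ell^2}{4}(e_2+e_2')^2\Big)
\end{equation}
in the sense of quadratic forms.
\end{prop}

\begin{proof}
Put $h=a_1+a_3$, so that $P_2=h^2-(a_2-1)^2$, $Q_2=(a_2+1)^2-w^2$ and
\begin{equation}\label{eq:L}
\frac{F_1}{F}=\frac{2h}{P_2}+\frac{2w}{Q_2},\qquad\frac{F_2}{F}=\frac{2(a_2+1)}{Q_2}-\frac{2(a_2-1)}{P_2}.
\end{equation}
The function $x_3-x_1=-\dot a_2\dot w$ is positive and decreasing, and $x_1\to\infty$. Hence $\dot a_1/\dot a_3=x_3/x_1\to1$. If $a_2$ were bounded, then $x_2$ would be bounded by \eqref{eq:log} and \eqref{eq:L}, and $\dot a_2=\sqrt F/(2x_2)$ would be bounded away from zero. So $a_2\to\infty$.

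By Lemma \ref{lem:Psi}, the ratio $r=\dot a_1/\dot a_2>1$ is increasing. If it had a finite limit $r_\infty$, then $h/a_2\to2r_\infty$, and \eqref{eq:log} and \eqref{eq:L} would give
\[
\frac{d\log r}{d\log a_2}=a_2\,\frac{F_2-rF_1}{F}\longrightarrow\frac{4(r_\infty^2-1)}{4r_\infty^2-1}>0,
\]
which is absurd. Thus $r\to\infty$ and $a_2/h\to0$.

It follows that $\dot x_2\sim h$ and $\dot h\sim2\sqrt{x_2}$. Integrating, we find $x_2^{3/2}\sim\frac38h^2$, and then $h\sim t^3/9$ and $x_2\sim t^4/36$. By \eqref{eq:L}, $d\log x_2=(2+o(1))\,d\log a_2$, so $a_2=t^{2+o(1)}$ and $h=a_2^{3/2+o(1)}$. Therefore
\[
d\log\frac{x_2}{(a_2+1)^2}=\Big(\frac{2w^2}{(a_2+1)Q_2}-\frac{2(a_2-1)}{P_2}\Big)da_2
\]
is integrable at infinity, and $a_2\sim\ell t^2/6$ for some $\ell>0$. Now $\dot a_2=\sqrt F/(2x_2)\sim\ell t/3$, and
\[
y_0\sim y_2\sim\frac{t^3}{9},\qquad y_1\sim y_3\sim\frac{\ell t^2}{6},\qquad x_1\sim x_3\sim\frac{\ell t^3}{18}.
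\]
Inserting this into \eqref{eq:metric2} gives \eqref{eq:ALC}.
\end{proof}

We can now prove the main result of this section.

\begin{thm}\label{thm:A7}
For every $s\in(0,1)$ there is exactly one $\beta=\beta(s)$ for which the solution with initial data \eqref{eq:initial} defines a complete metric $g_s$ on $M_{1,1}$. The function $\beta(s)$ is continuous. The metric $g_s$ has holonomy equal to $\G_2$ and satisfies \eqref{eq:ALC}, and its Lie algebra of Killing fields is $\su(2)\oplus\su(2)$. Different values of $s$ give metrics which are not homothetic.
\end{thm}

\begin{proof}
Fix $s$. The sets of $\beta$ of type I and of type II are open and disjoint, and they are non-empty by Lemma \ref{lem:shoot}. So there is a value $\beta(s)$ of type III, and it is unique by Proposition \ref{prop:unique}. By connectedness all smaller values are of type II and all larger ones of type I. As these types are open in $(s,\beta)$, the function $\beta(s)$ is continuous. Lemmas \ref{lem:local} and \ref{lem:complete} give a complete metric $g_s$. Conversely, suppose that a solution satisfying \eqref{eq:initial} is defined on $(0,\infty)$. Then the last paragraph of the proof of Proposition \ref{prop:sing} applies and shows that it is of type III.

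Suppose that the holonomy of $g_s$ is smaller than $\G_2$. Then there is a parallel vector field, and the de Rham decomposition is $\RR^n\times M'$ with $n\geq1$. The compact group $G_0$ fixes a point of $\RR^n$, so cohomogeneity one forces it to be transitive on $M'$. Homogeneous Ricci-flat manifolds are flat \cite{AK}, so $M_{1,1}$ would be $\RR^7$, which is false.

Let $\hat G$ be the identity component of the isometry group. It is not transitive, again by \cite{AK}. So it has the same orbits as $G_0$, and it is compact. The principal orbits have Euler characteristic zero, so $\hat G$ is as in Proposition \ref{prop:groups} (b). A subalgebra $\su(2)^2\subset\su(2)^3$ which is transitive on $\SU(2)^3/\Delta\SU(2)$ is a sum of two factors. Hence $\mfg_0$ is an ideal of $\hat\mfg$, and a complementary ideal commutes with it. An element $Y$ of this complement is given by a left-invariant vector field on $G_0$ which is independent of $t$ and invariant under $H$. So $Y=\lambda E_3+\mu E_3'$. It preserves
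\[
\omega=\tfrac{\dot z}2(e_1\wedge e_1'+e_2\wedge e_2')+\tfrac{\dot u}2(e_1\wedge e_1'-e_2\wedge e_2')+\dot a_3\,e_3\wedge e_3',
\]
and it rotates the first two summands with weights $\lambda-\mu$ and $\lambda+\mu$. Since $\dot z,\dot u>0$, we get $Y=0$.

A homothety between two of the metrics therefore preserves $\mfg_0$ and $N$. Consider the four-dimensional non-trivial part of the isotropy representation of $N$. By \eqref{eq:metric2}, the metric on it has two eigenvalues with respect to the Killing form, and their ratio is $y_1(0)/y_2(0)=(1-s)/(1+s)$. This determines $s$.
\end{proof}

\begin{rem}
The model \eqref{eq:ALC} is a circle bundle with fibres of constant length over a finite quotient of the conifold. The generator of $H$ sends $E_2+E_2'$ to its negative and so reverses the fibres, just as for the Atiyah--Hitchin metric. This is the behaviour predicted for the family $\mathbb A_7$ in \cite{Hori}. We have only determined the leading term at infinity, and we do not study the limits $s\to0$ and $s\to1$.
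\end{rem}

\section{Classification}\label{sec:class}

In this section we combine the above with the two known partial classifications. Both concern complete simply connected manifolds with holonomy $\G_2$ and an isometric action of cohomogeneity one.
\begin{itemize}
\item If the group is compact and simple, then the manifold is $\Lambda^2_-S^4$ or $\Lambda^2_-\CC P^2$ with the Bryant--Salamon metric \cite{CS}.
\item If the group is $G_0\times\U(1)$, acting as in Proposition \ref{prop:sing} (a), then up to scale the metric belongs to one of the following one-parameter families \cite[Sections 6 and 7]{FHN}: the families $\mathbb B_7$ and $\mathbb D_7$ on $S^3\times\RR^4$, and one family for each pair of coprime positive integers $m,n$, on a plane bundle $M_{m,n}$ over $S^2\times S^3$. Each family is taken to include its asymptotically conical member, which for $\mathbb B_7$ and $\mathbb D_7$ is the Bryant--Salamon metric.
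\end{itemize}

\begin{thm}\label{thm:main}
Let $M$ be a complete simply connected Riemannian manifold with holonomy $\G_2$, on which a compact Lie group acts isometrically with cohomogeneity one. Then $M$ is homothetic to
\begin{enumerate}
\item[(a)] $\Lambda^2_-S^4$ or $\Lambda^2_-\CC P^2$ with the Bryant--Salamon metric, or
\item[(b)] a member of one of the above families with symmetry $\SU(2)\times\SU(2)\times\U(1)$, or
\item[(c)] $(M_{1,1},g_s)$ for exactly one $s\in(0,1)$.
\end{enumerate}
Every $s\in(0,1)$ occurs, and no metric in {\rm(c)} is homothetic to one in {\rm(a)} or {\rm(b)}.
\end{thm}

\begin{proof}
We may assume that the group is connected and acts effectively. By Proposition \ref{prop:groups}, either a simple group acts with cohomogeneity one, which gives (a), or $G_0$ does so with finite principal isotropy group. In the latter case we apply Proposition \ref{prop:sing}. Its first alternative gives (b).

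In the second alternative, the solution is the one of Lemma \ref{lem:local} and is of type III. So $\beta=\beta(s)$. Since $|E_3-E_3'|\sim2t$, the circle $K$ acts on the normal plane of $N$ by $e^{\pm2i\theta}$. Hence $M=M_{1,1}$ and the metric is $g_s$. The remaining statements follow from Theorem \ref{thm:A7}, because the isometry groups in (a) and (b) have dimension at least seven.
\end{proof}

\end{document}
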